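\documentclass[preprint]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{conv}[lemma]{Convention}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\st}{{}^{*}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{frontmatter}
\title{Separable asymptotic cones by elementary means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of Sisto's theorems on separable and tree-like asymptotic cones. The results on metric spaces are read off from countable saturation. We then prove, in a self-contained way, that a group with one separable asymptotic cone is virtually nilpotent. Earlier proofs depend on the solution of Hilbert's fifth problem. Ours uses nothing deeper than the spectral theorem for compact operators.
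\end{abstract}
\end{frontmatter}

\section{Introduction}

An asymptotic cone records what remains of a metric space when all distances are divided by an infinite number. The construction comes from Gromov's work on groups of polynomial growth~\cite{Gr}, and its nonstandard form is due to van den Dries and Wilkie~\cite{vDW}. Sisto~\cite{Si} showed that separability is a very restrictive condition on a cone. His main theorem is the following.

\begin{thm}\label{proper:thm}
\begin{enumerate}
\item Every separable asymptotic cone is proper.
\item Let $Y$ be a metric space, $p\in\st Y$ and $\mu\ll\nu$. Assume that $C(Y,p,\rho)$ is separable for all scaling factors $\rho\in[\mu,\nu]$, and that $X=C(Y,p,\nu)$ is homogeneous. Then the Hausdorff and Minkowski dimensions of $X$ are finite.
\end{enumerate}
\end{thm}

The proof in~\cite{Si} is by contradiction. It compares packing numbers in $\st Y$ with packing and covering numbers in the cone, and uses a lemma on the cardinality of internal sets to build uncountable separated sets. We will argue directly from the fact that a countable cover of an internal set by internal sets has a finite subcover. Applied to a ball, this gives $(1)$. Applied to the interval of scales $[\mu,\nu]$, it gives $(2)$.

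The main application in~\cite{Si} is that a finitely generated group is virtually nilpotent if its cones are separable for all scaling factors in some interval $[\nu_1,\nu_2]$ with $\nu_1\ll\nu_2$. Our principal simplification concerns this result, which we will prove in its strongest form.

\begin{thm}\label{group:thm}
A finitely generated group with one separable asymptotic cone is virtually nilpotent.
\end{thm}

Sisto obtains his version by quoting Point's theorem~\cite{Po} on groups with a proper cone of finite Minkowski dimension. Sapir~\cite{Sa} later removed the assumption on the dimension by quoting a theorem of Hrushovski~\cite[Theorem 7.1]{Hr}, so Theorem~\ref{group:thm} is known (see~\cite[Theorem 2.8]{BG}). In both cases the difficulty lies in the quoted theorem, which rests on the structure theory of locally compact groups. The analytic proofs of Gromov's theorem~\cite{Kl,ST,Oz} avoid that theory, but they start from a polynomial bound on the volume of balls. What a separable cone provides is the hypothesis of the next statement.

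\begin{thm}\label{doubling:thm}
For each positive integer $K$ there is an integer $M(K)$ with the following property. Let $G$ be a finitely generated group with a word metric. Suppose that, for some integer $r\geq M(K)$, a ball of radius $2r$ is covered by $K$ balls of radius $r$. Then $G$ has a finite-by-nilpotent subgroup of index less than $M(K)$, and $G$ is virtually nilpotent.
\end{thm}

This statement follows from the work of Breuillard, Green and Tao~\cite{BGT}, which uses the Gleason--Yamabe theorem and gives no explicit $M(K)$. We will prove it from scratch in Section~\ref{var:sec}. We maximize a cubic form on the unit sphere of $\ell^2(G)$, and measure each element of $G$ by how far it moves the top eigenvectors of the Hessian at the maximum. Commutators of small elements turn out to be smaller still, which gives nilpotence. The proof involves no Lie groups, no results on linear or solvable groups, and no induction on dimension or growth rate.

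Several ingredients are borrowed. The reduction of Theorem~\ref{group:thm} to a covering property is Sapir's. Shrinking commutators go back to Bieberbach, Frobenius and Zassenhaus. Obtaining a commutator inequality from translates of a convolution is Gleason's idea~\cite{Gl}, and it is central to~\cite{BGT} (see also~\cite{Ta}). Kleiner~\cite{Kl} used doubling to obtain a finite-dimensional space of functions. On the real line, variational problems like ours are used to construct solitary waves~\cite{He}. Lemma~\ref{max:lem} is a concentration-compactness argument in the sense of Lions~\cite{Li}, and~\eqref{dk:eq} is a case of the Davis--Kahan inequality~\cite{DK}. What is new, as far as we know, is the use of a maximizer and its Hessian to get the commutator inequality.

Finally, we will merge Sisto's two arguments on real trees into one, which gives his classification.

\begin{thm}\label{tree:thm}
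A real tree which is an asymptotic cone of a finitely generated group is a point, a line, or has valency $2^{\aleph_0}$ everywhere.
\end{thm}

\section{Basic notation and definitions}

All balls $B(x,r)$ are closed. A metric space is proper if its balls are compact, and homogeneous if its isometry group is transitive. The valency of a real tree $X$ at $x$ counts the components of $X\setminus\{x\}$.

\begin{defn}
A proper homogeneous space has finite Minkowski dimension if there are $s>0$ and radii $r_k\to0$ such that a unit ball can be covered by $n_k$ balls of radius $r_k$ centered in it, with $n_kr_k^s$ bounded.
\end{defn}

\begin{conv}
The letter $G$ denotes a group with a finite symmetric generating set, word length $|\cdot|$ and metric $d(x,y)=|x^{-1}y|$. We write $B(r)=B(1,r)$ and $[g,h]=g^{-1}h^{-1}gh$. A group is finite-by-nilpotent if it has a finite normal subgroup with nilpotent quotient.
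\end{conv}

For an operator $T$ on a Hilbert space, $\|T\|$ is the operator norm. The squared Hilbert--Schmidt norm $\|T\|_{HS}^2$ is the sum of the squares of the matrix entries in an orthonormal basis. We will use two standard facts.

\begin{itemize}
\item[(F1)] If $\|T\|_{HS}<\infty$, then $T$ is compact and has at most $\|T\|_{HS}^2/\eta^2$ singular values $\geq\eta$. Hence $\|T-T'\|\leq\eta$ for some $T'$ of rank at most $\|T\|_{HS}^2/\eta^2$.
\item[(F2)] In the unit ball of a $q$-dimensional real normed space, a set whose points are more than $s$ apart has at most $(1+2/s)^q$ elements (compare volumes).
\end{itemize}

\section{Nonstandard extensions and asymptotic cones}

As in~\cite{Si}, $\st Y$ is the ultrapower of $Y$ with respect to a non-principal ultrafilter on $\N$. Internal sets are ultraproducts of sequences of sets. We write $st$ for the standard part, and $\mu\ll\nu$ when $\mu/\nu$ is infinitesimal. Besides the transfer principle we only need countable saturation (see~\cite{Go} for both).

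\begin{thm}[Saturation]
If countably many internal sets cover an internal set, then finitely many of them do. Equivalently, a countable family of internal sets with the finite intersection property has a common point.
\end{thm}

\begin{defn}
Let $Y$ be a metric space, $p\in\st Y$, and let $\nu\in\st\R$ be a scaling factor, that is, a positive infinite number. The formula $st(d(x,y)/\nu)$ defines a pseudometric on the set of $y\in\st Y$ with $d(p,y)/\nu$ finite. The associated metric space is the asymptotic cone $C(Y,p,\nu)$. We call the class $[y]$ the projection of $y$.
\end{defn}

For a group we use the word metric, which has the same cones as the Cayley graph. Left translations by $\st G$ show that these cones are homogeneous, and that we may take $1$ as the basepoint.

\section{Use of saturation for asymptotic cones}

\begin{lemma}\label{cover:lem}
Suppose that $C(Y,p,\nu)$ is separable, and let $t,s>0$ be real. Then the ball $B(p,t\nu)\subseteq\st Y$ is covered by finitely many balls of radius $s\nu$.
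\end{lemma}

\begin{proof}
Let $\{[y_n]\}_{n\in\N}$ be dense in the cone. The internal sets $B(y_n,s\nu)$ cover the internal set $B(p,t\nu)$, so finitely many of them do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proper:thm}]
Write $X=C(Y,p,\nu)$, and note that $B([p],t)$ is contained in the projection of $B(p,2t\nu)$.

$(1)$ By the lemma, balls in $X$ are totally bounded. It remains to recall why $X$ is complete. A Cauchy sequence has a subsequence $[y_k]$ with $d([y_k],[y_l])<2^{-k}$ for $l\geq k$. The balls $B(y_k,2^{-k}\nu)$ have the finite intersection property, and a common point projects to a limit.

$(2)$ Replacing $\mu$ by $\max\{\mu,\sqrt\nu\}$, we may assume that $\mu$ is infinite. For $n\in\N$ set
$$I_n=\{\rho\in[\mu,\nu]: B(p,2\rho)\text{ is covered by at most $n$ balls of radius }\rho/2\}.$$
These sets are internal and increasing, and by the lemma they cover $[\mu,\nu]$. So $I_n=[\mu,\nu]$ for some $n\geq2$. Taking $\rho=t\nu$ and projecting, we see that $B([p],t)$ is covered by $n$ balls of radius $t/2$, for each real $t\in(0,1]$. By homogeneity this holds for any center.

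Iterating, a unit ball is covered by $n^k$ balls of radius $2^{-k}$, and hence by $n^k$ balls of radius $2^{1-k}$ centered in it. Its Minkowski and Hausdorff dimensions are therefore at most $\log_2n$. As $X$ is a countable union of unit balls, its Hausdorff dimension has the same bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{group:thm}, given Theorem~\ref{doubling:thm}]
Let $C(G,1,\nu)$ be separable. By Lemma~\ref{cover:lem}, $B(2\nu)\subseteq\st G$ is covered by $K$ balls of radius $\nu/2$, for some $K\in\N$. Thus $r=\lfloor\nu\rfloor$ is at least $M(K)$, and $B(2r)$ is covered by $K$ balls of radius $r$. By transfer, some $r\in\N$ has these two properties in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tree:thm}]
Let $X=C(G,1,\nu)$ be a real tree and let $o=[1]$. If no point has valency at least $3$, then $X$ is a homogeneous interval, so it is a point or a line. Otherwise, by homogeneity, there is $l>0$ such that three segments of length $l$ leave each point in different directions. Let $\sigma:[0,l]\to X$ be one of those at $o$.

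Given $n\geq1$, choose distinct $t_1,\dots,t_n\in(0,\min\{l,1/n\})$. At $\sigma(t_i)$ one of the three segments branches off $\sigma$; call its other endpoint $x_i$. Then $d(o,x_i)<l+1/n$, and $d(x_i,x_j)>2l$ for $i\neq j$. Taking representatives, we get an internal set $Z\subseteq\st G$ with at least $n$ elements, which lie in $B((l+1/n)\nu)$ and are at least $2l\nu$ apart. By saturation, a single internal $Z$ has these properties for all $n$.

Being infinite and internal, $Z$ contains a copy of $\{0,\dots,\omega\}$ for some infinite $\omega\in\st\N$. The map $j\mapsto st(j/\omega)$ sends the latter set onto $[0,1]$, so $|Z|\geq2^{\aleph_0}$. The projections of any two elements of $Z$ are joined by a segment of length $2l$ with midpoint $o$. Hence the valency at $o$ is at least $2^{\aleph_0}$. Equality holds because $|X|\leq|G^\N|\leq2^{\aleph_0}$.
\end{proof}

\section{Use of a variational method for groups}\label{var:sec}

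In this section, which needs no nonstandard analysis, we prove Theorem~\ref{doubling:thm}. Set $A=B(r)$. By hypothesis $A^2\subseteq ZA$ for some set $Z$ with $|Z|\leq K$. By induction $A^k\subseteq Z^{k-1}A$, so
$$|B(kr)|\leq K^{k-1}|A|\qquad(k\geq1).$$

Give each point of $G$ mass $1/|A|$, and let $H$ be the resulting real $L^2$ space, with norm $\|\cdot\|$. The group acts isometrically on $H$ by $(gf)(x)=f(g^{-1}x)$. Consider the averaging operator
$$Rf(x)=\frac1{|A|}\sum_{y\in A}f(xy).$$
It is self-adjoint, it commutes with $G$, and $\|R\|\leq1$. Let $D_w$ denote multiplication by the function $w$. For $f,w\in H$ we have
\begin{equation}\label{R:eq}
|Rf(x)|\leq\|f\one_{xA}\|\leq\|f\|,\qquad \|RD_w\|_{HS}=\|w\|.
\end{equation}
The first estimate is Cauchy--Schwarz. The equality holds because column $y$ of the matrix of $RD_w$ consists of $|A|$ entries $w(y)/|A|$ and zeros.

\subsection{A maximizer}

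Define
$$J(f)=\int(Rf)^3,\qquad\lambda=\sup_{\|f\|=1}J(f).$$
By~\eqref{R:eq}, $J$ is a continuous $G$-invariant cubic form on $H$, and $\lambda\leq1$. Since $R\one_{A^2}=1$ on $A$ and $\|\one_{A^2}\|^2\leq K$, we also have $\lambda\geq K^{-3/2}$.

\begin{lemma}\label{max:lem}
There is a unit vector $f\geq0$ such that $J(f)=\lambda$, $Rf(1)\geq\lambda$ and, for every integer $m>24/\lambda^2$,
\begin{equation}\label{tail:eq}
\int_{|x|>(m+1)r}f^2\leq\frac6m.
\end{equation}
\end{lemma}

\begin{proof}
Take unit vectors $f_n$ with $J(f_n)\to\lambda$. Passing to absolute values and translating, we may assume that $f_n\geq0$ and that $Rf_n$ is largest at $1$. Then
\begin{equation}\label{peak:eq}
J(f_n)\leq Rf_n(1)\leq\|f_n\one_A\|.
\end{equation}
Fix $m>24/\lambda^2$ and consider the annuli $W_j=\{x:jr\leq|x|<(j+m)r\}$, for $j\in\Z$. Each point lies in exactly $m$ of them, and each ball $xA$ is contained in at least $m-2$ of them. Therefore
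$$(m-2)J(f_n)\leq\sum_jJ(f_n\one_{W_j})\leq\lambda\sum_j\|f_n\one_{W_j}\|^3\leq\lambda m\max_j\|f_n\one_{W_j}\|.$$
For large $n$ we have $J(f_n)\geq(1-1/m)\lambda$, so $\|f_n\one_W\|\geq1-3/m$ for some annulus $W$. Thus the integral of $f_n^2$ outside $W$ is at most $6/m$. By~\eqref{peak:eq}, its integral over $A$ is at least $\lambda^2/4>6/m$. So $W$ meets $A$, which forces $W\subseteq B((m+1)r)$.

We have shown that, for each $m$, all but finitely many $f_n$ satisfy~\eqref{tail:eq}. As balls are finite, a pointwise convergent subsequence of $(f_n)$ converges in norm. Its limit is the required $f$.
\end{proof}

Fix such an $f$ and set $u=Rf$, so that $0\leq u\leq1$ and $\|u\|\leq1$. The function $v\mapsto\lambda\|v\|^3-J(v)$ has a minimum at $f$, and differentiating gives
\begin{equation}\label{el:eq}
\lambda f=R(u^2).
\end{equation}

\subsection{Shrinking commutators}

The linearization of the right-hand side of~\eqref{el:eq} is
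$$L=2RD_uR.$$
This operator is self-adjoint and positive semidefinite. Moreover $\|L\|_{HS}\leq2$ by~\eqref{R:eq}, and $Lf=2\lambda f$ by~\eqref{el:eq}.

By (F1), $L$ has at most $16/\lambda^2$ eigenvalues $\geq\lambda/2$, counted with multiplicity. They cut $[\lambda/2,\lambda]$ into at most $17/\lambda^2$ pieces. So there is an interval $(a-\gamma,a)\subseteq[\lambda/2,\lambda]$ free of eigenvalues, where $\gamma=\lambda^3/34$.

Let $V$ be the span of the eigenvectors with eigenvalue at least $a$. Then $f\in V$ and $\dim V\leq16/\lambda^2$. Let $P$ be the orthogonal projection onto $V$ and let $Q=1-P$. Both commute with $L$, and $\|LQ\|\leq a-\gamma$.

\begin{defn}
The size of $g\in G$ is $N(g)=\|(g-1)P\|$.
\end{defn}

Since $G$ acts by isometries, we have
$$N(gh)\leq N(g)+N(h),\qquad N(g)=N(g^{-1})=\|P(g-1)\|.$$
The space $V$ need not be $G$-invariant. The key point is that the size of a small element can nevertheless be detected inside $V$.

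\begin{prop}\label{key:prop}
For every $g\in G$,
$$N(g)\leq\frac3{\gamma^2}\left(\|P(g-1)P\|+N(g)^2\right).$$
\end{prop}

\begin{proof}
Set $\delta=\|gf-f\|$ and $w=gu-u=R(gf-f)$. Then $\delta\leq N(g)$, and both $\|w\|$ and $\|w\|_\infty$ are at most $\delta$. Subtracting~\eqref{el:eq} from its translate by $g$, we get
$$\lambda(gf-f)=R(2uw+w^2)=L(gf-f)+R(w^2).$$
Apply $Q$. As $\|LQ\|\leq\lambda-\gamma$ and $\|w^2\|\leq\delta^2$, we find $\gamma\|Q(gf-f)\|\leq\delta^2$. Since $f=Pf$, it follows that
\begin{equation}\label{delta:eq}
\delta\leq\|P(g-1)P\|+\delta^2/\gamma.
\end{equation}

Next, $gLg^{-1}-L=2RD_wR$, so $\|gL-Lg\|\leq2\delta$. The operator $T=QgP$ satisfies $TL-LT=Q(gL-Lg)P$. As $L$ is invertible on $V$, with inverse of norm at most $1/a$, we obtain
$$a\|T\|\leq\|TL\|\leq\|LT\|+2\delta\leq(a-\gamma)\|T\|+2\delta,$$
that is,
\begin{equation}\label{dk:eq}
\|QgP\|\leq2\delta/\gamma.
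\end{equation}
Finally, $(g-1)P=P(g-1)P+QgP$. Combining~\eqref{dk:eq} with~\eqref{delta:eq} gives
$$N(g)\leq(1+2/\gamma)\|P(g-1)P\|+2\delta^2/\gamma^2,$$
which suffices because $\gamma\leq1$.
\end{proof}

From now on, $\eps=\gamma^2/30$.

\begin{cor}\label{comm:cor}
If $N(g),N(h)\leq\eps$, then $N([g,h])\leq N(h)/2$.
\end{cor}

\begin{proof}
Let $c=[g,h]$, so that $N(c)\leq4\eps$. From $hg(c-1)=gh-hg$ we get
$$c-1=(g-1)(h-1)-(h-1)(g-1)-(hg-1)(c-1).$$
Multiplying by $P$ on both sides yields
$$\|P(c-1)P\|\leq2N(g)N(h)+N(hg)N(c)\leq2\eps N(h)+2\eps N(c).$$
By the proposition,
$$N(c)\leq\frac3{\gamma^2}\bigl(2\eps N(h)+6\eps N(c)\bigr)=\frac15N(h)+\frac35N(c).\qedhere$$
\end{proof}

Let $\Gamma$ be the subgroup generated by the symmetric set $U=\{g:N(g)\leq\eps\}$.

\begin{cor}\label{nilp:cor}
The group $\Gamma$ is finite-by-nilpotent and virtually nilpotent.
\end{cor}

\begin{proof}
If $g\in U$, then $\|gu-u\|_\infty\leq\eps$, so $u(g^{-1})\geq u(1)-\eps\geq\lambda/2$. As $u$ is square-summable, $U$ is finite.

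Let $U_j=\{g:N(g)\leq2^{-j}\eps\}$ and $\Gamma_j=\langle U_j\rangle$. By Corollary~\ref{comm:cor}, $[g,h]\in U_{j+1}$ whenever $g\in U$ and $h\in U_j$. Hence each $\Gamma_j$ is normal in $\Gamma=\Gamma_0$, and $\Gamma_j/\Gamma_{j+1}$ is central in $\Gamma/\Gamma_{j+1}$. Since $U$ is finite, for large $j$ the set $U_j$ equals the finite subgroup $F=\{g:N(g)=0\}$. So $F$ is normal in $\Gamma$, and $\Gamma/F$ is nilpotent.

The centralizer of $F$ in $\Gamma$ has finite index. It is a central extension of a subgroup of $\Gamma/F$, so it is nilpotent.
\end{proof}

\subsection{The index}

It remains to show that $\Gamma$ is large, which we do by the pigeonhole principle.

\begin{lemma}\label{index:lem}
There is an integer $M(K)$, depending only on $K$, such that $A$ meets fewer than $M(K)$ left cosets of $\Gamma$.
\end{lemma}

\begin{proof}
Set $\eta=\eps\lambda/24$, $m=\lceil6/\eta^2\rceil$ and $E=B((m+3)r)$. By~\eqref{R:eq} and~\eqref{tail:eq}, we have $u\leq\eta$ outside $B((m+2)r)$. So $gu\leq\eta$ outside $E$ for every $g\in A$. Also, $\|RD_{\one_E}\|_{HS}^2=|E|/|A|\leq K^{m+2}$. By (F1), $RD_{\one_E}$ is within $\eta$ of an operator whose image $V'$ has dimension at most $K^{m+2}/\eta^2$. Let $P'$ be the orthogonal projection onto $V'$.

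A unit vector $v\in V$ equals $Lv'$ for some $v'$ with $\|v'\|\leq2/\lambda$. Hence $v=R(uz)$, where $z=2Rv'$ has norm at most $4/\lambda$. For $g\in A$, write $gv=R((gu)(gz))$. Discarding the part of $(gu)(gz)$ outside $E$ changes this vector by at most $\eta\|z\|$, and the result is within $\eta\|z\|$ of $V'$. Thus
$$\|gP-P'gP\|\leq8\eta/\lambda=\eps/3\qquad(g\in A).$$

If $g,h\in A$ lie in different left cosets of $\Gamma$, then $\|gP-hP\|=N(h^{-1}g)>\eps$, and so $\|P'gP-P'hP\|>\eps/3$. The operators $P'gP$ lie in the unit ball of $\mathrm{Hom}(V,V')$, whose dimension is at most $q=16K^{m+2}/(\lambda\eta)^2$. By (F2), $A$ meets at most $(1+6/\eps)^q$ cosets. Since $K^{-3/2}\leq\lambda\leq1$, this number is bounded in terms of $K$ alone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{doubling:thm}]
If $B(j+1)\Gamma=B(j)\Gamma$, then this set is invariant under left multiplication by the generators, so it equals $G$. Hence the number of cosets met by $B(j)$ increases strictly with $j$ until all cosets are met. In particular, $A$ meets at least $\min\{r+1,[G:\Gamma]\}$ of them. For $r\geq M(K)$, Lemma~\ref{index:lem} now gives $[G:\Gamma]<M(K)$, and Corollary~\ref{nilp:cor} completes the proof.
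\end{proof}

\begin{rem}
The constant $M(K)$ obtained above is at most doubly exponential in a power of $K+1$. Unlike~\cite{BGT}, the argument does not bound the nilpotency class in terms of $K$.
\end{rem}

\begin{rem}
Gromov's theorem was not used, and in fact it follows. If $G$ has polynomial growth, there is $K$ such that $|B(5s)|\leq K|B(s)|$ for arbitrarily large integers $s$. A maximal disjoint family of balls of radius $s$ centered in $B(4s)$ then has at most $K$ members. Doubling their radii gives a cover of $B(4s)$, so Theorem~\ref{doubling:thm} applies with $r=2s$.
\end{rem}

\end{document}
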